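# A linear-size (1+ε) flow sparsifier for planar and bounded-genus networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar network with $k$ terminals and arbitrary edge capacities has a planar multicommodity flow sparsifier of quality $1+\varepsilon$ with $k\cdot\varepsilon^{-O(1)}$ vertices. This settles the planar case of a problem of Andoni, Gupta, and Krauthgamer. On a surface of genus $g$, the same holds with $k+g$ in place of $k$. The main ingredient is a sparsification routine for networks drawn in a cylinder, where the routable demands are not determined by minimum cuts. We also prove that planar networks with six terminals on two faces have no exact flow sparsifiers of bounded size, which resolves a problem of Krauthgamer and Mosenzon.

## 1 Introduction

Vertex sparsification asks how far a graph can be compressed when only its behavior at a few vertices matters. A *network* is an undirected graph $G$ with positive edge capacities and a set $T$ of $k$ *terminals*. A *demand* assigns a nonnegative number to each pair of terminals, and $D(G)$ is the set of demands that can be routed in $G$ as a fractional multicommodity flow. A network $H$ with the same terminals is a *flow sparsifier of quality $q$* [14] if
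$$D(G)\subseteq D(H)\subseteq q\cdot D(G).$$
As in kernelization, one wants the size of $H$ to be polynomial in $k$, whatever the size and the capacities of $G$.

In general networks, quality $O(\log k/\log\log k)$ is achievable on the vertex set $T$ [9]. Constant quality is achievable with a size that depends on the total capacity at the terminals [7]. On the negative side, Krauthgamer and Mosenzon [12] showed that exact sparsifiers need unbounded size already for a constant number of terminals. Sparsifiers obtained by contractions are subject to further lower bounds [4, 6].

Planar networks admit sparsifiers of constant quality on the vertex set $T$ [9]. If all terminals lie on one face, there is an exact sparsifier with $O(k^2)$ vertices [10]. For terminals on $\gamma$ faces, quality $3\gamma$ is known with size $O(\gamma 2^{2\gamma}k^4)$ [13]. For the weaker task of preserving minimum cuts between sets of terminals, Chen and Tan [5] obtained quality $1+\varepsilon$ with $k(\log k/\varepsilon)^{O(1)}$ vertices. Passing from cuts to flows loses the flow-cut gap, which exceeds one already for two faces.

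Andoni, Gupta, and Krauthgamer [1] asked for flow sparsifiers of quality $1+\varepsilon$ whose size depends only on $k$ and $\varepsilon$. They achieved polynomial size when the non-terminals form an independent set. The question of size bounds was raised again in [12, Direction 2]. To our knowledge, no explicit bound was known for planar networks, even with all terminals on two faces. We answer the question for planar and bounded-genus networks, with the optimal dependence on $k$.

**Theorem 1.1.** *Let $G$ be a network with $k$ terminals, given with a drawing on the orientable surface of genus $g$, and let $0<\varepsilon\le 1/2$. In polynomial time one can compute a flow sparsifier of $G$ of quality $1+\varepsilon$ that has genus at most $g$ and $(k+g)\cdot\varepsilon^{-O(1)}$ vertices.*

A flow sparsifier preserves minimum cuts with the same quality, so Theorem 1.1 also removes the logarithmic factors from [5].

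Krauthgamer and Mosenzon [12, Direction 1] asked whether their lower bound for exact sparsifiers extends to planar networks. We show that it does. By [10], the number of faces in the following statement is the least possible.

**Theorem 1.2.** *For every $n$ there is a planar network with six terminals, lying on two faces, that has no flow sparsifier of quality $1$ with at most $n$ vertices, planar or otherwise.*

**Techniques.** We build on the approach of Jansen, Pilipczuk, and van Leeuwen [11] to planar kernels for Odd Cycle Transversal and Vertex Multiway Cut, which has its roots in [2, 17]. They cut the graph open so that all important objects lie on one short boundary. There, a separation problem becomes a connection problem in an auxiliary graph, which they sparsify before gluing the graph back. The obstacle is a long sequence of nested layers without terminals. They isolate such sequences with a tree of layers and compress them separately.

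We carry this plan over to flows as follows.

1. Cut the surface into discs and $O(k+g)$ cylinders, each with few boundary vertices.
2. If a cylinder has a long narrow neck, replace the neck by a single edge.
3. Cut each remaining cylinder into a disc along a shortest dual path, after merging the crossing points into a few vertices.
4. Sparsify all discs, glue them back, and repeat.

In a disc, the Okamura–Seymour theorem [16] turns flows into dual distances. Hence the distance emulators of Chang, Krauthgamer, and Tan [3] can take the place of the Steiner tree sparsifier of [11]. Dualizing these emulators is an idea of [5], and repeated shrinking through small separators is used in both [3] and [5].

The main new work is in Steps 2 and 3, which occupy Section 3. Section 4 proves Theorem 1.1, and Section 5 proves Theorem 1.2.

## 2 Preliminaries

Networks may have loops and parallel edges, and $c(e)$ is the capacity of an edge $e$. A *flow* assigns nonnegative values to paths between terminals. Its *congestion* is the largest ratio of load to capacity. The set $D(G)$ is a polytope and is closed under decreasing coordinates. Running times count arithmetic operations at unit cost.

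For networks with the same terminals, we write $G\approx_\eta H$ if $D(G)\subseteq e^\eta D(H)$ and $D(H)\subseteq e^\eta D(G)$. Errors add up when this relation is chained. In all lemmas, $0<\eta\le 1/2$.

**Lemma 2.1** (cf. [1]). *Let $G$ arise from the disjoint union of networks $G_1,\dots,G_m$ by identifying some of their terminals, possibly within the same $G_i$. Suppose that every terminal of $G$ is the image of a terminal. If $H$ arises in the same way from networks $H_i\approx_\eta G_i$, then $H\approx_\eta G$.*

*Proof.* Split the paths of a feasible flow in $G$ at all images of terminals. The parts in $G_i$ route a demand in $D(G_i)$. Reroute this demand in $H_i$ with congestion at most $e^\eta$, and concatenate the parts. The other direction is symmetric. ∎

### 2.1 Discs and cylinders

Let $\Sigma$ be a closed disc or a cylinder. A network *in* $\Sigma$ is drawn without crossings and meets $\partial\Sigma$ exactly in its terminals. When we replace it by another network in $\Sigma$, the terminals keep their positions. *Faces* are the components of $\Sigma\setminus G$, and *gaps* are the components of $\partial\Sigma\setminus T$.

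The *length* of a curve that avoids the vertices is the total capacity of the edges it crosses, counted with multiplicity. Such curves correspond to walks in the *dual* $G^*$, which has a vertex for each face and an edge of length $c(e)$ across each edge $e$.

In a disc, $\ell_G(\alpha,\beta)$ denotes the minimum length of a curve between gaps $\alpha$ and $\beta$. These gaps split the terminals into two intervals. They *separate* a pair of terminals if it has one member in each interval. By planar duality, $\ell_G(\alpha,\beta)$ is the capacity of a minimum cut between the intervals.

A *cylinder network* is a connected network in a cylinder with terminals on both boundary circles, called the *bottom* and the *top*. Its faces are simply connected, so closed walks in $G^*$ have winding numbers. For a face $x$, let $\rho(x)>0$ be the minimum length of a closed walk through $x$ that winds once around the cylinder.

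The universal cover of the cylinder is a strip carrying a periodic network $\widetilde G$. By *translations* we mean its deck transformations. For a cylinder network, separation and $\ell_G(\alpha,\beta)$ always refer to gaps and curves **of the strip**. Its boundary is ordered cyclically by following the bottom line to the right and then the top line to the left.

## 3 Sparsification in a cylinder

### 3.1 Overview

This section provides the following routine.

**Theorem 3.1.** *Given a cylinder network $G$ with $b$ terminals, one can compute, in time polynomial in $|G|$ and $1/\eta$, a network $H\approx_\eta G$ in the cylinder with $(b/\eta)^{O(1)}$ vertices.*

We will see that $D(G)$ is determined by the infinitely many numbers $\ell_G(\alpha,\beta)$. The difficult curves are those that wind around the cylinder many times. They are manageable if, from time to time, they can afford a detour to one fixed face.

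**Definition 3.2.** Let $\Lambda\ge1$. A cylinder network is *$\Lambda$-focused* if $G^*$ contains a path $\pi$ and a vertex $o\in V(\pi)$ such that:

- $\pi$ leads from a face containing a bottom gap to a face containing a top gap, and is a shortest path between its ends;
- $\operatorname{dist}(x,o)\le\Lambda\rho(x)$ for all $x\in V(\pi)$.

**Lemma 3.3.** *Given a $\Lambda$-focused cylinder network $G$ with $b$ terminals, together with $\pi$ and $o$, one can compute, in time polynomial in $|G|$ and $\Lambda/\eta$, a network $H\approx_\eta G$ in the cylinder with $(b\Lambda/\eta)^{O(1)}$ vertices.*

We first reduce the theorem to this lemma, by showing that a network that is not focused has a neck that behaves like a single edge. Sections 3.3–3.5 then prove the lemma.

### 3.2 From Lemma 3.3 to Theorem 3.1

*Proof of Theorem 3.1.* Put $\Lambda=1+4/\eta$. Move each terminal into the interior and make it a non-terminal. Join it to a new terminal at its old position by an edge whose capacity is the total capacity of its edges. This preserves $D(G)$, and now no cycle contains a terminal.

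Let $\pi$ be a shortest path in $G^*$ from the faces containing bottom gaps to the faces containing top gaps, and let $L$ be its length. Cap both boundary circles with discs. On the resulting sphere, these two sets of faces merge into faces $f_0$ and $f_1$. Let $\delta$ be the dual distance from $f_0$ on the sphere; faces of the cylinder inherit its values. On $\pi$, it equals the distance from the first vertex. Define
$$A=\min_{x\in V(\pi)}\bigl(\delta(x)+\Lambda\rho(x)\bigr),\qquad B=\max_{x\in V(\pi)}\bigl(\delta(x)-\Lambda\rho(x)\bigr).$$

If $A\ge B$, then $\operatorname{dist}(x,y)\le\Lambda(\rho(x)+\rho(y))$ for all $x,y\in V(\pi)$. A vertex $o$ of $\pi$ minimizing $\rho$ then shows that $G$ is $2\Lambda$-focused, and Lemma 3.3 applies. So assume $A<B$, which gives $0<A<B<L$.

For $0<t\le L$, consider the subgraph of the spherical dual induced by $\{x:\delta(x)\ge t\}$, and let $U_t$ be its component containing $f_1$. The complement of $U_t$ is connected too, because every other component is adjacent to the connected set $\{x:\delta(x)<t\}$. Hence the edges between $U_t$ and its complement are dual to a cycle $Q_t$ of $G$. We refer to the side of $Q_t$ containing $U_t$ as *above*. The sets $U_t$ are nested, although the cycles may share vertices and edges.

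If $e\in Q_t$, then the two faces $x,y$ at $e$ satisfy $\delta(x)<t\le\delta(y)$. Therefore
$$\text{the set }\{t: e\in Q_t\}\text{ has measure at most }c(e).\tag{1}$$

Obtain $G_1$ from $G$ by collapsing $Q_A$ and everything above it into a vertex $z_1$. Obtain $G_2$ by collapsing $Q_B$ and everything below it into a vertex $z_2$. Let $w$ be the maximum flow value in $G$ from the bottom terminals to the top terminals. Let $G^\flat$ consist of $G_1$, $G_2$, and an edge $z_1z_2$ of capacity $w$.

**Claim 3.4.** *With $z_i$ as a terminal, each $G_i$ is a $\Lambda$-focused cylinder network.*

*Proof.* Let $\pi'$ be the prefix of $\pi$ on which $\delta<A$, and let $o$ be its last vertex. The face $o$ is incident with $Q_A$, so we can open a top boundary circle at $z_1$ inside this face. The dual of $G_1$ is the subgraph of $G^*$ below $Q_A$. Hence $\pi'$ remains a shortest path and $\rho$ does not decrease. For $x\in V(\pi')$ we have $\operatorname{dist}(x,o)\le A-\delta(x)\le\Lambda\rho(x)$.

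For $G_2$, use the suffix of $\pi$ on which $\delta\ge B$ and its first vertex $o$. Here $\operatorname{dist}(x,o)\le\delta(x)-B\le\Lambda\rho(x)$. ⌟

**Claim 3.5.** $D(G)\subseteq D(G^\flat)\subseteq(1+\eta/2)D(G)$.

*Proof.* Take a feasible flow in $G$. Project bottom–bottom paths to $G_1$ and top–top paths to $G_2$. Project each bottom–top path to both, and join the projections by $z_1z_2$. These last paths have total value at most $w$, which proves the first inclusion.

For the second, let $x_1$ and $x_2$ attain $A$ and $B$. Let $W_i$ be a closed dual walk through $x_i$ with winding number one and length $\rho_i=\rho(x_i)$. Choose
$$s\in[\delta(x_1)+\rho_1,\;A]\qquad\text{and}\qquad t\in[B,\;\delta(x_2)-\rho_2]$$
uniformly at random. These intervals have lengths $(\Lambda-1)\rho_1$ and $(\Lambda-1)\rho_2$.

All faces on $W_1$ have $\delta<s$, so $W_1$ lies strictly below $Q_s$. As it winds around the cylinder, every path from a bottom terminal to $Q_s$ crosses it. All faces on $W_2$ have $\delta>t$, and $x_2\in U_t$, so $W_2$ lies strictly above $Q_t$. Thus every path from a top terminal to $Q_t$ crosses $W_2$.

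Consider a feasible flow in $G^\flat$ on simple paths. Keep the paths that stay strictly below $Q_s$ or strictly above $Q_t$. Of every other path keep two *stubs*. A stub starts at an end of the path and follows its edges in $G$ until it first reaches $Q_s$ (from a bottom terminal) or $Q_t$ (from a top terminal). The bottom stubs all cross $W_1$, so their total value is at most $\rho_1$. Likewise, the top stubs have total value at most $\rho_2$.

Next take a maximum bottom–top flow in $G$, scaled down to the total bottom–top demand. From each of its paths keep the subpath that ends at the first vertex on $Q_t$ and starts at the last vertex on $Q_s$ up to that point. The edges of these possibly trivial *bridges* lie strictly between the two cycles. Thus everything kept so far respects the capacities.

Reconnect the two stubs of a bottom–bottom path along $Q_s$, and those of a top–top path along $Q_t$. Distribute the bridges among the bottom–top paths, and connect them to their stubs along $Q_s$ and $Q_t$. This routes the whole demand. It adds load at most $\rho_1$ to each edge of $Q_s$ and at most $\rho_2$ to each edge of $Q_t$. By (1), the expected added load on $e$ is at most $2c(e)/(\Lambda-1)=\eta c(e)/2$. Averaging the flows over $s$ and $t$ proves the claim. ⌟

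Apply Lemma 3.3 with error $\eta/2$ to $G_1$ and $G_2$. Stack the two results with the edge $z_1z_2$ between them. Lemma 2.1 and Claim 3.5 show that this network is as required. ∎

### 3.3 Toolbox for networks in a disc

We use two known results. The first is the fractional form of the Okamura–Seymour theorem. It suffices to test its cut condition on intervals of terminals, since a minimal cut splits the terminals of a component into two intervals.

**Theorem 3.6** ([16]). *Let $G$ be a network in a disc. A demand $d$ lies in $D(G)$ if and only if, for all gaps $\alpha,\beta$, the total demand of the pairs separated by $\alpha,\beta$ is at most $\ell_G(\alpha,\beta)$.*

The second is the aligned emulator for one-hole instances.

**Theorem 3.7** ([3]). *Let $\Gamma$ be a connected plane graph with positive edge lengths and $p\ge2$ distinguished vertices on its outer face. In time polynomial in $|\Gamma|$ and $1/\eta$, one can compute a plane graph $\Gamma'$ with edge lengths and $p(\log p/\eta)^{O(1)}$ vertices such that:*

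1. *the distinguished vertices lie on the outer face of $\Gamma'$ in the same cyclic order;*
2. *their pairwise distances in $\Gamma$ and $\Gamma'$ agree within a factor $e^\eta$.*

A weaker size bound is enough for us.

**Corollary 3.8.** *There is a constant $c_0$ such that, given a network $G$ in a disc with $p$ terminals, one can compute, in time polynomial in $|G|$ and $1/\eta$, a network $H\approx_\eta G$ in the disc with at most $p^{7/6}\eta^{-c_0}$ vertices.*

*Proof.* The terminal sets of different components do not interleave, so the components can be handled in disjoint subdiscs. A component with at most one terminal needs no edges. Assume therefore that $G$ is connected and $p\ge2$.

Distinct gaps then lie in distinct faces. Apply Theorem 3.7 to $G^*$ with these faces distinguished. We may take $\Gamma'$ to be connected and simple, with positive lengths. Draw it in the disc with each distinguished vertex in its gap.

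The terminals of $G$ lie in distinct faces of this drawing. Let $H$ be its dual, with each terminal representing its own face, and use the lengths as capacities. By Euler's formula, $H$ has $O(|V(\Gamma')|)$ vertices. Since $H^*=\Gamma'$, the functions $\ell_H$ and $\ell_G$ agree within a factor $e^\eta$. Now apply Theorem 3.6. ∎

### 3.4 Unrolling the cylinder

Let $d$ be a demand in a cylinder network. A *lift* of $d$ is a translation-invariant demand on the terminals of the strip, supported on finitely many orbits of pairs. We require that the values of the orbits above each pair $\{s,t\}$ sum to $d(s,t)$. A lift *fits* $G$ if, for all gaps $\alpha,\beta$ of the strip, the pairs separated by $\alpha,\beta$ have total value at most $\ell_G(\alpha,\beta)$.

The next lemma is essentially the cylinder case of Schrijver's homotopic flow-cut theorem [19]. We derive it directly from Theorem 3.6.

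**Lemma 3.9.** *For a cylinder network $G$, we have $d\in D(G)$ if and only if some lift of $d$ fits $G$.*

*Proof.* Given a feasible routing of $d$, take all lifts of its paths. They respect the capacities of $\widetilde G$, and their ends define a lift of $d$. A path whose ends are separated by $\alpha,\beta$ crosses every curve between these gaps. Hence the lift fits.

Conversely, suppose that a lift fits. Fix a simple curve from a bottom gap to a top gap, and let $L$ be its length. Its lifts divide the strip into rectangles. Take the union of $N$ consecutive rectangles and collapse its left and right sides into two new terminals. This yields a network $G_N$ in a disc. Give it the lifted demands whose two ends both belong to it.

A curve between gaps of $G_N$ is a curve of the same length in the strip. So Theorem 3.6 provides a feasible routing in $G_N$. Discard the paths through the two new terminals; their total value is at most $2L$. Project the remaining paths to $G$. The congestion is at most $N$, because each edge has at most $N$ lifts inside the rectangles.

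Every orbit in the support has at least $N-N_0$ pairs in $G_N$, where $N_0$ does not depend on $N$. After division by $N$, we have feasibly routed at least $(1-N_0/N)d(s,t)-2L/N$ between each pair $s,t$. Let $N\to\infty$ and use that $D(G)$ is closed. ∎

**Corollary 3.10.** *If cylinder networks $G$ and $G'$ have the same terminals and $\ell_{G'}\le q\,\ell_G$, then $D(G')\subseteq q\,D(G)$.*

### 3.5 Placing portals and cutting open

We cut along a shortest dual path, as in Reif's minimum cut algorithm [18]. The task is to ensure that this creates few new terminals.

*Proof of Lemma 3.3.* Draw $\pi$ as a simple curve between a bottom and a top gap. Let $\pi_i$, $i\in\mathbb Z$, be its lifts, and let $o_i$ be the lift of $o$ on $\pi_i$. Let $\Delta_i$ be the part of the dual of $\widetilde G$ between $\pi_i$ and $\pi_{i+1}$, including both paths.

Each $\pi_i$ is a shortest path. A walk that leaves $\Delta_i$ returns through the same bounding path, so distances between vertices of $\Delta_i$ are realized inside $\Delta_i$. A shortest path from $\Delta_i$ to $\Delta_j$, where $i\le j$, makes its first visits to $\pi_{i+1},\dots,\pi_j$ in this order. It can therefore be chosen as a concatenation of paths in $\Delta_i,\dots,\Delta_j$, with one *transition vertex* on each of $\pi_{i+1},\dots,\pi_j$. Call such a shortest path *normal*.

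Assign each gap of the strip to a rectangle that it meets, consistently with translations. The *anchors* of $\Delta_i$ are $o_i$ and the faces of the $b$ gaps assigned to it. Put $M=\lceil 8\Lambda/\eta\rceil$. For each anchor of $\Delta_0$, each $0\le j\le2M$, and each anchor of $\Delta_j$, store one normal path between the two anchors. The projections of all their transition vertices to $\pi$ are the *portals*. There are $O(b^2M^2)$ portals.

Subdivide each edge crossed by $\pi$ at the crossing point, giving both halves its capacity. The portals split the sequence of crossing points into groups. Identify each group into one vertex by shrinking the arc of $\pi$ that it spans. Call the resulting cylinder network $G'$. Clearly $D(G)\subseteq D(G')$.

In $G'$, a curve can still follow any walk in $\Delta_i$, and it can cross $\pi$ at any portal. Hence all translates of the stored paths survive with unchanged lengths.

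**Claim 3.11.** $\ell_{G'}\le(1+\eta/2)\,\ell_G$.

*Proof.* By translation and symmetry, consider gaps $\alpha$ and $\beta$ assigned to $\Delta_0$ and $\Delta_m$, with $m\ge0$. If $m\le2M$, a shortest path between them is stored.

Otherwise let $\gamma$ be a normal path between them, with transition vertices $x_1,\dots,x_m$. Let $\gamma_i$ be its part from $x_i$ to $x_{i+1}$, and write $|\gamma_i|$ for its length. Project $\gamma_i$ to the cylinder and close it along $\pi$. The resulting walk has winding number one. Since $\pi$ is a shortest path, its length is at most $2|\gamma_i|$. By Definition 3.2, the subpath of $\pi_i$ between $x_i$ and $o_i$ thus has length at most $2\Lambda|\gamma_i|$.

Split $\{1,\dots,m-1\}$ into blocks of $M$ consecutive indices and a final remainder of fewer than $M$ indices. In each block, select an index $i$ minimizing $|\gamma_i|$, and add a detour from $x_i$ to $o_i$ and back. The detours have total length at most $(4\Lambda/M)|\gamma|\le\eta|\gamma|/2$.

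The new walk visits a sequence of anchors, from $\alpha$ to $\beta$, in which consecutive indices differ by at most $2M$. Replace each part between consecutive anchors of this sequence by a translate of a stored path. This does not increase the length, and it gives a curve for $G'$. ⌟

Corollary 3.10 now yields $G'\approx_{\eta/2}G$. The curve $\pi$ meets $G'$ only in the $O(b^2M^2)$ identified vertices. Cut along it and make both copies of each such vertex terminals. We obtain a network in a disc with $O(b^2M^2)$ terminals. Apply Corollary 3.8 with error $\eta/2$, and glue the two sides together again. Lemma 2.1 completes the proof. ∎

## 4 Flow sparsifiers on surfaces

### 4.1 Finding where to cut

Let $G$ be a simplicial triangulation of a surface, and let $\emptyset\ne X\subseteq V(G)$. A *corner* of $G[X]$ is an angle between consecutive edges at a vertex; an isolated vertex has one corner. Each corner belongs to a face of $G[X]$.

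**Observation 4.1.** *Every face of $G[X]$ either is a triangle of $G$ or contains exactly one component of $G-X$. In the second case, each of its corners contains an edge leading to that component.*

Indeed, any two triangles in the face are joined by a chain of triangles whose shared edges have an end outside $X$. This connects all vertices inside the face. Moreover, a corner containing no edge belongs to a triangle with all three vertices in $X$, and that triangle is itself a face.

The next proof adapts the tree of layers and its important nodes from [11, Section 5.1]. We use the pieces left by a separator in place of outerplanarity layers.

**Lemma 4.2.** *Let $G$ be a simplicial triangulation of the orientable surface of genus $g$, with $n$ vertices and $k\ge1$ terminals, and let $h\ge2$ be an integer. In polynomial time one can find $X\supseteq T$ such that:*

1. *$|X|=O(n/h+(k+g)h^2)$;*
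2. *every face of $G[X]$ is an open disc or an open cylinder, and has at most $2h^3$ corners;*
3. *only $O(k+g)$ faces are cylinders.*

*Proof.* Deleting $O(\sqrt{gn})=O(n/h+gh)$ vertices makes $G$ planar [8]. Deleting a further $O(n/h)$ vertices leaves components with at most $h^2$ vertices each [15]. Both sets can be found in polynomial time. Let $X_1$ consist of these vertices, the terminals, and the $O((n+g)/h)$ vertices of degree more than $h$. By Observation 4.1, every face of $G[X_1]$ has at most $h^3$ corners.

Thicken the drawing of $G[X_1]$ slightly. Its boundary circles split the surface into *black* pieces, one for each component of $G[X_1]$, and *white* pieces, one for each face. Let $\mathbb T$ be the connected bipartite multigraph with a node for each piece and an edge for each circle. By additivity of the Euler characteristic, $g$ is the cycle rank of $\mathbb T$ plus the sum of the genera of the pieces.

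Fix a spanning tree of $\mathbb T$. Mark the nodes that contain a terminal, have positive genus, or are incident with a non-tree edge. At most $k+2g$ nodes are marked. A node is *important* if it is marked or has degree at least three in the subtree spanned by the marked nodes. There are $O(k+g)$ important nodes, and they split that subtree into $O(k+g)$ paths.

*Keep* the important nodes and all neighbors of important white nodes. Let $X$ be the set of vertices in kept pieces. A white piece contains at most $h^2$ vertices, so Property 1 holds.

The graph $G[X]$ consists of the kept black components and everything drawn in the kept white faces. So each of its faces is either a triangle of $G$ or corresponds to the union of the pieces in a component $Z$ of $\mathbb T$ minus the kept nodes.

Such a $Z$ is a tree of pieces of genus zero. Its union is therefore a sphere with one hole for each edge leaving $Z$. The subtree spanned by the kept nodes arises from the one spanned by the marked nodes by attaching leaves at important nodes. Hence it has no branching node in $Z$, and only one or two edges leave $Z$. If two edges leave $Z$, then $Z$ contains the non-kept part of one of the $O(k+g)$ paths. This proves Property 3.

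Finally, each edge leaving $Z$ joins a white node of $Z$ to a kept black node. The corresponding boundary walk already bounded a face of $G[X_1]$, so it has at most $h^3$ corners. This proves Property 2. ∎

### 4.2 Obtaining the sparsifier

**Lemma 4.3.** *There is a constant $a\ge1$ with the following property. Given a connected network $G$ with $n$ vertices and $k\ge2$ terminals, drawn with genus at most $g$, one can compute a drawn network $H\approx_\eta G$ of genus at most $g$ with at most*
$$n/4+(k+g)\eta^{-a}$$
*vertices. The running time is polynomial in the input size and $1/\eta$.*

*Proof.* Delete loops and merge parallel edges. Replace each face by discs, which does not raise the genus. Two barycentric subdivisions then give a simplicial triangulation $G^+$ with $O(n+g)$ vertices.

Subdivided edges keep their capacities. Give the new edges positive capacities of total at most $(\eta/2)\min_e c(e)$. Each stretch of a flow path along new edges can be replaced by a path along old edges, since $G$ is connected. Thus $G^+\approx_{\eta/2}G$.

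Apply Lemma 4.2 to $G^+$, with $h$ to be chosen, and cut the surface along $G^+[X]$. Each face that contains vertices becomes a network in a closed disc or cylinder, with one terminal per corner. At an isolated vertex of $G^+[X]$, we open a small boundary circle inside an incident triangle. By Observation 4.1, these networks are connected.

Apply Corollary 3.8 to the discs and Theorem 3.1 to the cylinders, all with error $\eta/2$. Glue the results into their faces to obtain $H$. By Lemma 2.1, $H\approx_{\eta/2}G^+$.

By Euler's formula there are $O(|X|+g)$ corners in total. A disc with $p\le2h^3$ corners contributes $O(p\sqrt h\,\eta^{-c_0})$ vertices, and a cylinder contributes $(h/\eta)^{O(1)}$. Hence
$$|V(H)|\le O\!\left(\frac{\eta^{-c_0}}{\sqrt h}\right)n+(k+g)(h/\eta)^{O(1)}.$$
Take $h=\lceil C\eta^{-2c_0}\rceil$ for a sufficiently large constant $C$. ∎

*Proof of Theorem 1.1.* The genera of the drawings induced on the components sum to at most $g$, so we may treat the components separately. Assume that $G$ is connected and $k\ge2$.

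Put $\kappa=k+g$ and $\eta_0=\varepsilon/(8a)$. While the current number $n$ of vertices exceeds $4\kappa\eta_0^{-a}$, apply Lemma 4.3 with
$$\eta=(4\kappa/n)^{1/a}<\eta_0.$$
The result has at most $n/2$ vertices. Its terminals lie in one component, and we discard the others.

There are $O(\log|V(G)|)$ rounds, each taking polynomial time. From one round to the next, $\eta$ grows by a factor of at least $2^{1/a}$. The total error is therefore at most
$$\frac{\eta_0}{1-2^{-1/a}}\le2a\eta_0=\varepsilon/4.$$
Multiply the final capacities by $e^{\varepsilon/4}$. This gives a flow sparsifier of quality $e^{\varepsilon/2}\le1+\varepsilon$ with at most $4\kappa(8a/\varepsilon)^a$ vertices. ∎

## 5 A lower bound for exact sparsifiers

Like [12], we use the complexity of the polytope $D(G)$ to bound the size of a sparsifier from below. In our construction, curves with different winding numbers produce many vertices in a two-dimensional section of it.

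*Proof of Theorem 1.2.* Fix $N\ge1$, and put $S=3(1+\dots+N)$ and $K=S+N$. In the strip $\mathbb R\times[0,1]$, place terminals $s_i=(i,0)$ and $t_i=(i,1)$ for $i\in\mathbb Z$. For every $i$, draw the following straight *strands*:

- a strand $s_it_i$ of capacity $K$;
- strands $s_it_{i+3j}$ of capacity $1$, for $j=1,\dots,N$.

Put a vertex at every crossing. The quotient by the translation by $3$ is a cylinder network $G$ with six terminals.

Say that the pair $\{s_i,t_{i+\theta}\}$ has *twist* $\theta$. Let $\alpha_i$ and $\beta_i$ be the gaps immediately to the right of $s_i$ and $t_i$. The gaps $\alpha_i,\beta_{i+m}$ separate exactly $|m-\theta|$ pairs of twist $\theta$. Every curve between them crosses the separated strands, and a generic straight segment crosses only these, once each. Thus
$$\ell_G(\alpha_i,\beta_{i+m})=\lambda(m):=K|m|+\sum_{j=1}^N|m-3j|.$$
In particular, $\lambda(0)=S$. Counting separated strands also shows that $\ell_G(\alpha_i,\alpha_{i+m})$ and $\ell_G(\beta_i,\beta_{i+m})$ are at least $(K+N)|m|$.

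For $0\le y\le x$, let $d_{x,y}$ ask for $x-y$ units between $s_i$ and $t_i$, and for $y$ units between $s_i$ and $t_{i-1}$, for each $i$ modulo $3$. Let $P$ be the polygon of all $(x,y)$ with $d_{x,y}\in D(G)$.

**Claim 5.1.** *For all $(x,y)\in P$ and all integers $m$, we have $mx+4y\le3S+\lambda(m)$.*

*Proof.* Take a fitting lift of $d_{x,y}$, which exists by Lemma 3.9. For $i=0,1,2$, add its inequality for $\alpha_i,\beta_{i+m}$ and three times its inequality for $\alpha_i,\beta_i$. The right-hand sides sum to $3(3S+\lambda(m))$.

On the left, an orbit of twist $\theta$ has coefficient
$$|m-\theta|+3|\theta|\ge m-\theta+3|\theta|.$$
This is always at least $m$. If $\theta\equiv-1\pmod 3$, then $\theta\le-1$ or $\theta\ge2$, and it is at least $m+4$. So the left-hand sides sum to at least $3(mx+4y)$. ⌟

**Claim 5.2.** *The polygon $P$ has at least $N+1$ vertices.*

*Proof.* For $r\in\{0,\dots,N\}$, put
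$$u=3(1+\dots+r),\qquad v=S-u,\qquad x=K+2r-N,\qquad y=v+u/2.$$
Then $y\le S\le x\le K+N$. For $m\ge0$ we have
$$\lambda(m)\ge Km+\sum_{1\le j\le r}(m-3j)+\sum_{r<j\le N}(3j-m)=xm-u+v,\tag{2}$$
with equality for $m=3r+1$ and $m=3r+2$.

Lift $d_{x,y}$ by giving value $v$ to each pair of twist $-1$, value $x-y$ to each pair of twist $0$, and value $u/2$ to each pair of twist $2$. Every terminal has total demand $x\le K+N$, so the inequalities for two gaps on the same line hold. The gaps $\alpha_i,\beta_{i+m}$ separate total value
$$\varphi(m)=v|m+1|+(x-y)|m|+\tfrac u2|m-2|.$$
We compare this with $\lambda(m)$.

- If $m\le-1$, then $\varphi(m)=x|m|+u-v\le(K+N)|m|+S=\lambda(m)$.
- If $m=0$, then $\varphi(0)=S=\lambda(0)$.
- If $m=1$, then $\varphi(1)=x+v\le K-N+S=\lambda(1)$, because $2r\le u$.
- If $m\ge2$, then $\varphi(m)=xm-u+v\le\lambda(m)$ by (2).

So the lift fits, and $(x,y)\in P$ by Lemma 3.9. For $m\in\{3r+1,3r+2\}$ we have
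$$3S+\lambda(m)=xm+2u+4v=mx+4y.$$
Hence $(x,y)$ lies on two non-parallel supporting lines from Claim 5.1, and is a vertex of $P$. Different values of $r$ give different values of $x$. ⌟

Suppose that $H$ has $n$ vertices and $D(H)=D(G)$. Merge its parallel edges. The arc-flow formulation for six commodities expresses $P$ as a projection of a polytope defined by $O(n^2)$ inequalities. So $P$ has $2^{O(n^2)}$ vertices, and Claim 5.2 gives $n=\Omega(\sqrt{\log N})$. Since $N$ is arbitrary, the theorem follows. ∎

## 6 Conclusions

Several questions remain. First, we did not optimize the exponent of $1/\varepsilon$, and the right dependence is unknown even for six terminals on two faces. Second, our proof needs a drawing on a surface, and we do not know whether size $k\cdot\varepsilon^{-O(1)}$ is possible in every class that excludes a fixed minor. Third, the emulators in Theorem 3.7 need not be minors of their input. Can the flow sparsifier be a reweighted minor of $G$? Fourth, the case of vertex capacities is open, as Theorem 3.6 has no exact analogue for them.
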